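# Purity for torsors under reductive groups, and the Colliot-Thélène–Panin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a regular semilocal domain that contains a field or, more generally, is geometrically regular over a Dedekind domain. Let $G$ be any reductive $R$-group scheme. We prove that a $G$-torsor over the fraction field that extends in codimension one extends to $R$. This settles the local purity conjecture of Colliot-Thélène and Sansuc for all unramified regular local rings. For the same rings we deduce the conjecture of Colliot-Thélène and Panin: if the generic fibre of $G$ has a parabolic subgroup of a given type, then so does $G$.

## 1. Introduction

Throughout, $D$ is a field or a Dedekind domain, semilocal rings are Noetherian, and reductive group schemes have connected fibres. Call a semilocal domain *admissible* if it is flat with geometrically regular fibres over some $D$. Examples are all regular semilocal domains containing a field, and all regular local rings $(R,\mathfrak m)$ of mixed characteristic $(0,p)$ with $p\notin\mathfrak m^2$.

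Let $G$ be a reductive group scheme over a regular semilocal domain $R$ with fraction field $K$. The Grothendieck–Serre conjecture says that $H^1(R,G)\to H^1(K,G)$ is injective. For rings containing a field it was proved by Fedorov–Panin and Panin [FP, Pa3], and Fedorov [Fe] simplified the proof. Liu [Li] recently proved it for all admissible rings.

The companion problem is to determine the image. The *purity conjecture*, which goes back to [CTS, Question 6.4], predicts that the only conditions are in codimension one. We prove this.

**Theorem A.** *Let $R$ be admissible with fraction field $K$, and let $G$ be a reductive $R$-group scheme. If a class in $H^1(K,G)$ comes from $H^1(R_{\mathfrak p},G)$ for every prime $\mathfrak p$ of height one, then it comes from $H^1(R,G)$. Thus, inside $H^1(K,G)$,*
$$H^1(R,G)=\bigcap_{\operatorname{ht}\mathfrak p=1}H^1(R_{\mathfrak p},G).$$

This implies the conjecture of Colliot-Thélène and Panin [Če2, Conjecture 3.3.3] for admissible rings.

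**Theorem B.** *For $R$ and $G$ as in Theorem A, every parabolic subgroup of $G_K$ is $G(K)$-conjugate to the generic fibre of a parabolic subgroup of $G$. In particular, a scheme of parabolic subgroups of fixed type has an $R$-point if it has a $K$-point.*

**Theorem C.** *Let $R$ be admissible with fraction field $K$, and let $\mathfrak p$ range over its primes of height one.*

1. *Purity (the first assertion of Theorem A) also holds when $G$ is an extension of a finite étale or constant group by a reductive group.*
2. *A reductive $K$-group that has a reductive model over every $R_{\mathfrak p}$ has one over $R$.*
3. *Let a reductive $R$-group $G$ act on an $R$-scheme $Y$ that is, étale locally on $R$, of the form $G/H$ with $H$ reductive. A $G(K)$-orbit in $Y(K)$ that meets every $Y(R_{\mathfrak p})$ meets $Y(R)$.*

### Previous results

Purity was known in the following cases.

- Rings of dimension at most two, and groups of multiplicative type [CTS].
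- For local rings containing $\mathbb Q$: split groups of type $A_n$ and split orthogonal and spin groups [Pa2], the group $G_2$, and certain $F_4$-torsors [ChP].
- Orthogonal groups over admissible local rings in which $2$ is invertible [Pa1, PPi, PG].

For general $G$ it was open even for henselian local rings of smooth varieties. That case is a hypothesis in the computation of the $\mathbb A^1$-connected components of $BG$ in [EKW]. Semilocality cannot be dropped, since purity fails for $\mathrm{PGL}_p$ on some smooth affine complex varieties [AW].

Theorem B was known for quadrics when $2$ is invertible ([Pa1, PPi, PG]; see also [Q]), for Borel subgroups [Če1, Li], for inner forms of type $A$ in characteristic zero (see [PG, §1]), and for some exceptional varieties [PPe]. It is recorded in [PG, §1] as open even for local rings of smooth varieties.

Theorems A and B place no restriction on the group, the dimension or the residue fields. When $R$ contains a field, our proofs use only published results. In mixed characteristic they also use Liu's preprint [Li]. We make no claim about ramified regular local rings that are not admissible.

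### Method

We first prove purity for henselian local rings (§3). We cut by a hypersurface, deform the torsor along a formal arc, and algebraize the result to a torsor on a projective line.

We then pass from henselizations to semilocal rings (§§4–5). Suppose that a torsor $E$ is defined outside a closed set $Z$, and is generically isomorphic to a torsor $F$ on an étale neighbourhood of $Z$. One cannot patch $E$ and $F$ directly, because the divisor along which the isomorphism fails need not descend to $\operatorname{Spec}R$. The main point is that this divisor can be moved until it does descend.

Several ingredients adapt known ideas. Deforming along a curve through the diagonal and equating the two group schemes is standard in work on the Grothendieck–Serre conjecture [PSV, Fe]. The formal patching is of the kind used by Harbater [Ha]. The estimate in Lemma 4.5 is a form of Quillen's dilation argument [Qu], and its iteration is modelled on Gromov's composed sprays [Gr]. Dilation and functions with poles along a boundary also appear in [Li], for a different purpose.

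## 2. Preliminaries

### 2.1. Gerbes

A *reductive gerbe* over a scheme is a gerbe $\mathcal G$ that is étale locally isomorphic to $BG$ for a reductive group scheme $G$. It is a smooth algebraic stack of finite presentation. For objects $E,F\in\mathcal G(Y)$, the group $\operatorname{Aut}(F)$ is reductive over $Y$, and $\operatorname{Isom}(F,E)$ is a right torsor under it. For Theorem A alone, the reader may take $\mathcal G=BG$ and read "torsor" for "object".

Let $\mathcal G$ be a reductive gerbe over a regular ring $R$ with total ring of fractions $K$, and let $\xi\in\mathcal G(K)$. We say that $\xi$ *extends to* an $R$-algebra $S$ if some $F\in\mathcal G(S)$ is isomorphic to $\xi$ over $S\otimes_RK$. In that case $\xi$ extends to every $S$-algebra. If $\xi$ extends to a filtered colimit, it extends to one of the terms. We call $\xi$ *unramified* if it extends to $R_{\mathfrak p}$ for all $\mathfrak p$ of height one.

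**Theorem 2.1.** *Let $\mathcal G$ be a reductive gerbe over an admissible ring $R$. Every unramified object of $\mathcal G(K)$ extends to $R$.*

### 2.2. Results that we use

**(F1)** Over an admissible ring, a generically trivial torsor under a reductive group is trivial. See [FP, Pa3, Fe] for rings containing a field, [Gu] for dimension one, and [Li, Theorem 1.2] in general.

**(F2)** If $H$ is reductive over a two-dimensional regular local ring, then every $H$-torsor on the punctured spectrum extends to the whole spectrum [CTS, Théorème 6.13].

**(F3)** If $H$ is reductive over a field $L$, then an $H$-torsor on $\mathbb P^1_L$ that is trivial at $\infty$ is trivial at $0$. See [Gi]; a more general statement is [ČF, Theorem 3.5].

**(F4)** If $(A,I)$ is a henselian pair and $Y$ is a smooth affine $A$-scheme, then $Y(A)\to Y(A/I)$ is surjective [El]. This has three standard consequences.

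- **(a)** A torsor under a reductive $A$-group is trivial if it is trivial modulo $I$.
- **(b)** If $A$ is a regular domain, every isomorphism modulo $I$ between two reductive $A$-groups lifts to $A$. Indeed, the scheme of isomorphisms is a disjoint union of smooth affine $A$-schemes [SGA3, XXIV §1 and X 5.14].
- **(c)** If $A$ is henselian local with residue field $k$, then $\mathcal G(A)\to\mathcal G(k)$ is bijective on isomorphism classes. For surjectivity, lift a $k$-point to a smooth affine chart [LMB, 6.3].

### 2.3. Two elementary lemmas

**Lemma 2.2.** *Let $R$ be a regular domain and let $\xi\in\mathcal G(K)$ be unramified. Then $\xi$ is the generic fibre of an object over an open $U\subset\operatorname{Spec}R$ whose complement has codimension at least $3$. If $\xi$ extends to $R_{\mathfrak q}$ for a given prime $\mathfrak q$, we can arrange that $\mathfrak q\in U$.*

*Proof.* Spread out $\xi$, or its extension to $R_{\mathfrak q}$, to an object $E$ over an open set $U$. Suppose that a generic point $y$ of the complement has height at most $2$. Then $U\cap\operatorname{Spec}R_y$ is the punctured spectrum of $R_y$, and $E$ extends from it to $R_y$. In height one this is the hypothesis. In height two, isomorphisms extend uniquely across codimension two, because Isom-schemes are affine. The extension can therefore be constructed étale locally, where (F2) applies.

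Spread out this extension to an open $V\ni y$. After shrinking $V$, the identification with $E$ is defined on $U\cap V$, so we can glue and enlarge $U$. The process stops because $R$ is Noetherian. ∎

A $D$-algebra is *essentially smooth* if it is a localization of a smooth one. Let $R$ be an essentially smooth semilocal domain. By the Chinese remainder theorem, there are *coordinates* $x_1,\dots,x_n\in R$, that is, elements whose differentials form a basis of $\Omega_{R/D}$. Then $R$ is a localization of an étale $D[x_1,\dots,x_n]$-algebra.

Hence, for any $b_1,\dots,b_n\in tR[t]$, there is a unique $D$-algebra map
$$\theta\colon R\to R[[t]],\qquad \theta\equiv\mathrm{id}\pmod t,\qquad\theta(x_i)=x_i+b_i.$$
It factors through the henselization of $R[t]$ along $(t)$. For each maximal ideal $\mathfrak m$, it induces a map $\widehat R_{\mathfrak m}\to\widehat R_{\mathfrak m}[[t]]$. When $b_i=t^{e_i}$ for a tuple $e$ of positive integers, we write $\theta_e$.

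**Lemma 2.3.** *For each maximal ideal $\mathfrak m\subset R$, let $w_{\mathfrak m}\in\widehat R_{\mathfrak m}$ be an element outside $(\mathfrak m\cap D)\widehat R_{\mathfrak m}$. Then there is an $e$ such that, for every $\mathfrak m$, the image of $\theta_e(w_{\mathfrak m})$ in $(R/\mathfrak m)[[t]]$ is nonzero.*

*Proof.* Fix $\mathfrak m$. Put $k=R/\mathfrak m$ and $R_0=R_{\mathfrak m}/(\mathfrak m\cap D)R_{\mathfrak m}$, and let $\kappa$ be the residue field of $D$ at $\mathfrak m\cap D$. The completion of $R_0\otimes_\kappa k$ at its tautological $k$-point is $k[[u_1,\dots,u_n]]$, where $u_i=x_i-\bar x_i$. The map $R_0\to k[[u]]$ is flat and local. So is $\widehat R_0\to k[[u]]$, which is therefore injective. Thus $w_{\mathfrak m}$ gives a nonzero power series in the $u_i$. The series in the statement is obtained from it by substituting $u_i=t^{e_i}$.

Take $e_1=1$. For $j\ge2$, the elements $u_j-u_1^m$ with $m\geq1$ are pairwise non-associate primes of the factorial ring $k[[u_1,\dots,u_j]]$. So a nonzero series stays nonzero under $u_j\mapsto u_1^m$ for all but finitely many $m$. We can therefore choose $e_n,\dots,e_2$ successively, for all $\mathfrak m$ at once. ∎

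## 3. The henselian case

Recall that a polynomial over a local ring is *distinguished* if it is monic and its other coefficients lie in the maximal ideal.

**Lemma 3.1.** *Let $(A,\mathfrak m)$ be a complete regular local ring with fraction field $L$, and put $B=A[[t]]$. Let $z\in\mathfrak m$, let $h\in A[t]$ be distinguished of positive degree, and let $H$ be a reductive $A$-group. Let $\mathcal U\subset\operatorname{Spec}B$ be an open set whose complement has codimension at least $2$, and which contains $\operatorname{Spec}(B\otimes_AL)$ and $\operatorname{Spec}(B/z)[1/h]$.*

*If an $H$-torsor $\mathcal T$ on $\mathcal U$ is trivial over $(B/z)[1/h]$, then its fibre at the $L$-point $t=0$ is trivial.*

*Proof.* **Step 1: patching modules.** Put $P=\mathbb P^1_A$. The divisor $V(h)\subset\mathbb A^1_A$ is closed in $P$ and has affine complement. Let $C$ be the $z$-adic completion of $\Gamma(P\setminus V(h),\mathcal O)$, and let $S$ be the $z$-adic completion of $B[1/h]$.

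Let $\mathscr P$ be the tensor category of triples $(M,N,\alpha)$, where $M$ is a $B$-module, $N$ is a $C$-module, and $\alpha\colon M\otimes_BS\to N\otimes_CS$ is an isomorphism. Call a triple *finite* if $M$ and $N$ are finitely generated. Pullback gives a tensor functor
$$\rho\colon\operatorname{QCoh}(P)\to\mathscr P.$$

This functor identifies coherent sheaves with finite triples. Modulo $z^m$, this is formal gluing [St, 05ES] for the map $(A/z^m)[t]\to B/z^m$, which is flat and is an isomorphism modulo $h$. Now pass to the limit over $m$, using Grothendieck's existence theorem on $P$ and the $z$-adic completeness of the Noetherian rings $A,B,C,S$.

The functor $\rho$ commutes with filtered colimits. So does $\operatorname{Hom}$ out of a coherent sheaf or a finite triple. Every quasi-coherent sheaf on $P$ is a filtered colimit of coherent ones. Hence $\rho$ is fully faithful, and its essential image contains all filtered colimits of finite triples.

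**Step 2: patching the torsor.** Since $z$ lies in the Jacobson radical of $S$, the map $\operatorname{Spec}S\to\operatorname{Spec}B$ lands in $\mathcal U$. By (F4a), $\mathcal T_S$ is trivial. A trivialization defines a triple
$$\mathscr A=\big(\Gamma(\mathcal T,\mathcal O),\ \mathcal O(H)\otimes_AC,\ \alpha\big).$$
It is a commutative algebra in $\mathscr P$, with a coaction of $\mathcal O(H)$ coming from right translation.

Write $\mathcal O(H)$ as a filtered union of finite $A$-submodules $V_\lambda$ that are subcomodules for left translation [Se, §1.5]. The direct image of $\mathcal O_{\mathcal T}$ on $\mathcal U$ is the filtered union of the twists $\mathcal V_\lambda=\mathcal T\times^HV_\lambda$. Each $\mathcal V_\lambda$ is coherent and torsion-free, so it embeds in some $\mathcal O_{\mathcal U}^{\oplus r}$. Since $\Gamma(\mathcal U,\mathcal O)=B$, the $B$-module $\Gamma(\mathcal U,\mathcal V_\lambda)$ is finite. Therefore $\mathscr A$ is the filtered colimit of the finite triples
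$$\big(\Gamma(\mathcal U,\mathcal V_\lambda),\ V_\lambda\otimes_AC,\ \alpha_\lambda\big).$$

By Step 1, $\mathscr A$ comes from a scheme $\mathcal Q$, affine over $P$, with an action of $H$. Its pullback to $\mathcal U$ is $\mathcal T$, and its pullback to $C$ is the trivial torsor.

**Step 3: conclusion.** The map $\operatorname{Spec}B\sqcup\operatorname{Spec}C\to P$ is flat. Its image contains all closed points because $h$ is distinguished, so it is faithfully flat. Since $\operatorname{Spec}(B\otimes_AL)\subset\mathcal U$, descent shows that $\mathcal Q$ is an $H$-torsor over $\mathbb P^1_L$.

The section $\infty\in P(A)$ factors through $\operatorname{Spec}C$, because $A$ is $z$-adically complete. So this torsor is trivial at $\infty$. By (F3) it is trivial at $0$. ∎

**Proposition 3.2.** *Let $A$ be the completion of an essentially smooth local $D$-algebra $R$, and let $\mathcal G$ be a reductive gerbe over $A$. Every unramified $\xi\in\mathcal G(\operatorname{Frac}A)$ extends to $A$.*

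*Proof.* We use induction on $d=\dim A$, allowing $D$ to vary. By Lemma 2.2, $\xi$ comes from an object $E$ on $U=\operatorname{Spec}A\setminus Z$, where $\operatorname{codim}Z\ge3$. So we may assume $d\geq3$.

**Step 1: a hypersurface.** After localizing $D$, assume that $D\to R$ is local. Let $\pi$ generate the maximal ideal of $D$, with $\pi=0$ if $D$ is a field. Choose coordinates on $R$. The residues of some subset $x'$ of them form a transcendence basis of the residue field of $R$ over $D/\pi$. Replace $D$ by $D[x']_{(\pi)}$, and call the remaining coordinates $x_1,\dots,x_n$. The residue field extension is now finite, and $n=d-\dim D\ge2$.

Let $\varphi\in D[x_1]$ be a monic lift of the minimal polynomial of the residue of $x_1$, and put $z=\varphi(x_1)\in R$. The ring $D_1=D[x_1]/(\varphi)$ is a field or a discrete valuation ring, with maximal ideal $(\pi)$. The ring $R/z$ has dimension $d-1$ and is essentially smooth over $D_1$, with coordinates $x_2,\dots,x_n$.

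The set $Z\cap V(z)$ has codimension at least $2$ in $V(z)$. By induction, $E|_{U\cap V(z)}$ is generically isomorphic to an object over $A/z$. By (F4c), applied to $A$ and $A/z$, that object lifts to some $F\in\mathcal G(A)$. Put
$$H=\operatorname{Aut}(F),\qquad T=\operatorname{Isom}(F|_U,E).$$
It suffices to show that $T$ is generically trivial.

The spectrum of $(A/z)_{(\pi)}$ lies in $U$. This ring is a field or a discrete valuation ring, so $T$ is trivial over it by (F1). Hence there is $w\in A\setminus(\pi,z)$ such that $\operatorname{Spec}(A/z)[1/w]$ lies in $U$ and $T$ is trivial over it.

**Step 2: a deformation preserving the hypersurface.** Apply Lemma 2.3 to the $D_1$-algebra $R/z$ and the element $w \bmod z$, obtaining $e_2,\dots,e_n$. Define $\theta\colon A\to B=A[[t]]$ as in §2.3 by
$$\theta(x_1)=x_1,\qquad\theta(x_i)=x_i+t^{e_i}\quad(i\ge2).$$
Then $\theta(z)=z$ and $\theta(w)\notin\mathfrak m_AB$. By Weierstrass preparation, $t\,\theta(w)$ is a unit times a distinguished polynomial $h$ of positive degree.

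Let $\mathcal U,\mathcal Z\subset\operatorname{Spec}B$ be the preimages of $U,Z$ under $\theta$. By (F4b), there is an isomorphism $\theta^*H\simeq H_B$ that is the identity modulo $t$. So $\mathcal T=\theta^*T$ is an $H$-torsor on $\mathcal U$ restricting to $T$ at $t=0$. By the choice of $w$, it is defined and trivial over $(B/z)[1/h]$.

The map $\theta$ is the inclusion $A\subset B$ followed by the automorphism $\sum a_it^i\mapsto\sum\theta(a_i)t^i$ of $B$. Hence $\operatorname{codim}\mathcal Z\ge3$ and $\dim\mathcal Z\le d-2$. Since $\mathcal Z\cap V(z)\subset V(h)$, the closed fibre of $\mathcal Z\to\operatorname{Spec}A$ is finite. By completeness, $\mathcal Z$ is finite over $A$. For reasons of dimension it therefore misses the generic fibre of $\operatorname{Spec}B\to\operatorname{Spec}A$.

Lemma 3.1 now shows that $T$ is generically trivial. ∎

**Corollary 3.3.** *Let $D$ be excellent, let $R$ be an essentially smooth local $D$-algebra, and let $\mathcal G$ be a reductive gerbe over $R$. Every unramified $\xi\in\mathcal G(K)$ extends to the henselization $R^h$.*

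*Proof.* By Lemma 2.2 and flatness, $\xi$ stays unramified over $\widehat R$. By Proposition 3.2 and (F4c), some $F\in\mathcal G(R^h)$ is isomorphic to $\xi$ over $\operatorname{Frac}\widehat R$.

Thus the affine variety $\operatorname{Isom}(F,\xi)$ over $\operatorname{Frac}R^h$ has a point $(y_1/y_0,\dots,y_r/y_0)$ with $y_i\in\widehat R$ and $y_0\ne0$. Homogenize its equations and clear denominators. Artin approximation [Ar, Theorem 1.10] gives solutions in $R^h$ arbitrarily close to $(y_i)$, and hence one with $y_0\ne0$. So $F$ and $\xi$ are isomorphic over $\operatorname{Frac}R^h=R^h\otimes_RK$. ∎

## 4. Excision

### 4.1. Neighbourhoods

Let $I$ be an ideal of a Noetherian ring $A$. A *neighbourhood* of $I$ is a ring
$$A'=(1+IA_1)^{-1}A_1,$$
where $A_1$ is an étale $A$-algebra with $A/I\simeq A_1/IA_1$. The ideal $IA'$ lies in the Jacobson radical of $A'$, and $A/I^m\simeq A'/I^mA'$ for all $m$. In particular, $A'$ is semilocal if $A/I$ is. The henselization $A^h_I$ is the filtered colimit of the neighbourhoods of $I$.

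**Lemma 4.1.** *Let $A'$ be a neighbourhood of $I$, and let $v\in A'$ be such that $A'/v$ is finite over $A$. Let $J\subset A$ be the preimage of $vA'$. Then $A/J\simeq A'/v$ and $JA'=vA'$.*

*Moreover, let $W\subset\operatorname{Spec}A$ be an open set containing $W_0=\operatorname{Spec}A\setminus V(J)$, and let $W'$ be its preimage in $\operatorname{Spec}A'$. For every reductive gerbe $\mathcal G$ over $A$,*
$$\mathcal G(W)\simeq\mathcal G(W_0)\times_{\mathcal G(A'[1/v])}\mathcal G(W').$$

*Proof.* Put $Q=A'/v$. Since $A/J\subset Q$ is finite, every maximal ideal of $A/J$ lies under one of $Q$, and so contains $I$. We have $Q=A/J+IQ$, so $Q=A/J$ by Nakayama's lemma. For every $m$,
$$A'/(J+I^m)A'=A/(J+I^m)=Q/I^mQ.$$
Krull's intersection theorem gives $JA'=vA'$.

The ring $A'$ is the filtered colimit of the étale $A$-algebras $A_1[1/g]$ with $g\in1+IA_1$. The kernel of the surjection $A_1/JA_1\to A'/JA'=A/J$ is killed by one such $g$. So cofinally many of these algebras are isomorphic to $A$ modulo $J$. The last assertion follows by Nisnevich descent and passage to the limit. ∎

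We use Zariski's main theorem in the following form.

**Lemma 4.2.** *Let $Q_1$ be an algebra of finite type over a Noetherian ring $A$, and let $\mathfrak c\subset Q_1$ be an ideal. Assume that $Q_1/\mathfrak c$ is finite over $A$ and that $Q_1$ is quasi-finite over $A$ at the closed points of $V(\mathfrak c)$. Put $Q=(1+\mathfrak c)^{-1}Q_1$. Then there are a finite $A$-algebra $\bar Q$ and an ideal $\mathfrak a\subset\bar Q$ with $Q=(1+\mathfrak a)^{-1}\bar Q$ and $\mathfrak aQ=\mathfrak cQ$. In particular, $\bar Q/\mathfrak a=Q_1/\mathfrak c$.*

*Proof.* The quasi-finite locus is open. After inverting an element of $1+\mathfrak c$, we may therefore assume that $Q_1$ is quasi-finite over $A$. By Zariski's main theorem, $\operatorname{Spec}Q_1$ is open in $\operatorname{Spec}\bar Q$ for a finite $A$-algebra $\bar Q$. The subscheme $\operatorname{Spec}Q_1/\mathfrak c$ is finite over $A$, hence closed in $\operatorname{Spec}\bar Q$. Let $\mathfrak a$ be its ideal. For some $g\in1+\mathfrak a$ we have $\bar Q[1/g]=Q_1[1/g]$, and the claim follows. ∎

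The next lemma produces divisors to which Lemma 4.1 applies.

**Lemma 4.3.** *Let $A$ be semilocal, let $A'$ be a neighbourhood of $I$, let $h\in A'[s]$ be monic, and let $N\ge1$. Then there is $\psi\in I^NA'$ such that $A'/h(\psi)$ is finite over $A$.*

*Proof.* By Lemma 4.2, $A'=(1+\mathfrak a)^{-1}\bar A$, where $\bar A$ is finite over $A$ and $\mathfrak aA'=IA'$. Let $\mathfrak n_1,\dots,\mathfrak n_r$ be the maximal ideals of $\bar A$ that do not contain $\mathfrak a$. Write $h=s^d+\sum_{i<d}c_is^i$.

Choose $g\in1+\mathfrak a$ that lies in every $\mathfrak n_j$ and is such that every $gc_i$ comes from $\bar A$. Put
$$\psi=(1-g)^N/g^2\in I^NA'.$$
Then
$$g^{2d}h(\psi)=(1-g)^{Nd}+g\sum_{i<d}(gc_i)(1-g)^{Ni}g^{2(d-i-1)}.$$
So $g^{2d}h(\psi)$ is the image of an element $\bar v\in1+g\bar A$. This element lies in no $\mathfrak n_j$. Hence every maximal ideal of $\bar A/\bar v$ contains $\mathfrak a$, and $A'/h(\psi)=\bar A/\bar v$. ∎

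### 4.2. Deforming a generically trivial torsor

Write $A\{s\}=(1+sA[s])^{-1}A[s]$. If $a$ lies in the Jacobson radical of $A$, then $s\mapsto a$ defines a map $A\{s\}\to A$, written $f\mapsto f(a)$. For an open $\mathcal U\subset\operatorname{Spec}A\{s\}$ and a torsor $\mathcal T$ on it, we denote the pullbacks along this map by $\mathcal U_a$ and $\mathcal T_a$.

**Lemma 4.4.** *Let $R$ be an essentially smooth semilocal domain over $D$, and let $H$ be a reductive $R$-group. Let $T$ be a generically trivial $H$-torsor on an open $U\subset\operatorname{Spec}R$ whose complement has codimension at least $2$. Then there are an open $\mathcal U\subset\operatorname{Spec}R\{s\}$, an $H$-torsor $\mathcal T$ on $\mathcal U$, and a monic $h\in R[s]$ such that:*

1. *$\mathcal U_0=U$ and $\mathcal T_0\simeq T$;*
2. *$\mathcal U$ contains $\{h\ne0\}$, and $\mathcal T$ is trivial over $\{h\neq0\}$;*
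3. *$\mathcal T$ is Zariski locally trivial.*

*Proof.* **Step 1: a deformation over a neighbourhood.** For each maximal ideal $\mathfrak m$, the ideal $(\mathfrak m\cap D)R_{\mathfrak m}$ is a prime of height at most one. Let $\mathfrak p_{\mathfrak m}$ be its preimage in $R$. The torsor $T$ is defined over the semilocalization of $R$ at the $\mathfrak p_{\mathfrak m}$, and is trivial there by (F1). So there is $w\in R$, outside all the $\mathfrak p_{\mathfrak m}$, such that $T$ is defined and trivial over $R[1/w]$.

Choose $e$ by Lemma 2.3 with all $w_{\mathfrak m}=w$. View $\theta=\theta_e$ as a map to the henselization of $R[t]$ along $(t)$. By (F4b) and finite presentation, there is a neighbourhood $B$ of $(t)\subset R[t]$ such that $\theta$ factors through $B$, together with an isomorphism $\theta^*H\simeq H_B$ that is the identity modulo $t$. We always regard $B$ as an $R$-algebra through $R\subset R[t]$.

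Then $\theta^*T$ is an $H$-torsor on $\mathcal U'=\theta^{-1}(U)\subset\operatorname{Spec}B$. It restricts to $T$ at $t=0$. It is defined and trivial over $B[1/v]$, where
$$v=t^2\theta(w).$$

**Step 2: a new coordinate.** Put $Q=B/v$. For each $\mathfrak m$, the ring $B/\mathfrak mB$ is a discrete valuation ring with completion $(R/\mathfrak m)[[t]]$, and $v$ is nonzero in it. So Lemma 4.2 applies to a finite type model of $Q$, with $\mathfrak c=(t^2)$. We obtain
$$Q=(1+\mathfrak a)^{-1}\bar Q,\qquad\bar Q\text{ finite over }R,\qquad\bar Q/\mathfrak a=R[t]/(t^2).$$
By the Chinese remainder theorem, choose $\bar s\in\bar Q$ that is congruent to $t$ modulo $\mathfrak a$ and lies in none of the maximal ideals not containing $\mathfrak a$. Make $\bar Q$ an $R[s]$-algebra by $s\mapsto\bar s$.

The localization $\bar Q\otimes_{R[s]}R\{s\}$ of $\bar Q$ is finite over $R\{s\}$. So its maximal ideals contain $\bar s$. They correspond to the maximal ideals of $\bar Q/\bar s$, and hence contain $\mathfrak a$. Thus $1+\mathfrak a$ is invertible in this localization. Conversely, $1+sR[s]$ is invertible in $Q$. Therefore
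$$Q=\bar Q\otimes_{R[s]}R\{s\},$$
and $Q$ is finite over $R\{s\}$.

Lift the image of $\bar s$ in $Q$ to an element $s\in B$. Then $s\equiv t\pmod{t^2B}$, so $sB=tB$ and $ds$ generates $\Omega_{B/R}$. Hence $B$ is a neighbourhood of $(s)\subset R\{s\}$.

**Step 3: patching.** Lemma 4.1 gives an ideal $J\subset R\{s\}$ with $R\{s\}/J\simeq B/v$ and $JB=vB$. Since $\bar s$ is integral over $R$, the ideal $J$ contains a monic polynomial $h$.

The complement of $\mathcal U'$ is a closed subset of $V(v)\simeq V(J)$. Let $\mathcal U$ be the complement of its image in $\operatorname{Spec}R\{s\}$. The preimage of $\mathcal U$ in $\operatorname{Spec}B$ is $\mathcal U'$. By Lemma 4.1, we can patch $\theta^*T$ with the trivial torsor on the complement of $V(J)$. This gives a torsor $\mathcal T$ on $\mathcal U$ satisfying (1) and (2).

Finally, $\mathcal T$ is generically trivial and the local rings of $\mathcal U$ are essentially smooth over $D$. So (3) follows from (F1). ∎

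We now show that all sufficiently close members of this family are isomorphic.

**Lemma 4.5.** *Let $A$ be a regular domain, let $I$ be an ideal in its Jacobson radical, and let $H$ be a reductive $A$-group. Let $\mathcal U\subset\operatorname{Spec}A\{s\}$ be open, with $\mathcal U_0=\operatorname{Spec}A\setminus V(I)$. Let $\mathcal T$ be a Zariski locally trivial $H$-torsor on $\mathcal U$. Then there is $N\geq1$ such that $\mathcal U_\psi=\mathcal U_0$ and $\mathcal T_\psi\simeq\mathcal T_0$ for all $\psi\in I^N$.*

*Proof.* For $a,b\in I$, write $a\sim b$ if $\mathcal U_a=\mathcal U_b$ and $\mathcal T_a\simeq\mathcal T_b$. We will repeatedly use that $p(b)-p(a)\in(b-a)A$ for all $p\in A\{s\}$.

Choose a closed embedding $H\subset\mathrm{GL}_m$ [Th, Corollary 3.2]. Write $\mathcal U$ as a union of principal opens $\{g_i\ne0\}$, for $1\le i\le r$, over which $\mathcal T$ has sections $\sigma_i$. Write $\sigma_j=\sigma_i\gamma_{ij}$. Choose $M$ such that all the matrices $(g_ig_j)^M\gamma_{ij}$ have entries in $A\{s\}$, and put $\ell=3M+1$.

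**Claim 1.** *If $a,b\in I$ and $b-a\in g_i(a)^\ell I$ for some $i$, then $a\sim b$.*

Put $f=g_i(a)$. If $f=0$ then $a=b$, so assume $f\ne0$. The element $g_i(b)\in f(1+I)$ is a unit multiple of $f$. So $\mathcal U_a$ and $\mathcal U_b$ both contain $\{f\ne0\}$. Since $a\equiv b\pmod f$, they also have the same intersection with $V(f)$. Hence they are equal.

Over $\{f\neq0\}$, define an isomorphism $\mathcal T_a\to\mathcal T_b$ by $\sigma_i(a)\mapsto\sigma_i(b)$. We show that it is regular at each point $y\in\mathcal U_a\cap V(f)$. Let $\mathcal O$ be the local ring at $y$, and choose $j$ with $g_j(a)\in\mathcal O^\times$. Then $g_j(b)\in\mathcal O^\times$ as well. In the trivializations $\sigma_j(a)$ and $\sigma_j(b)$, our isomorphism is given by
$$\delta=\gamma_{ji}(b)\gamma_{ij}(a)=1+\big(\gamma_{ji}(b)-\gamma_{ji}(a)\big)\gamma_{ij}(a)\in H(\mathcal O[1/f]).$$
The entries of $\gamma_{ij}(a)$ lie in $f^{-M}\mathcal O$. Those of $\gamma_{ji}(b)-\gamma_{ji}(a)$ lie in $(b-a)f^{-2M}\mathcal O$. So the entries of $\delta-1$ lie in $f\mathcal O$, and
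$$\delta\in\mathrm{GL}_m(\mathcal O)\cap H(\mathcal O[1/f])=H(\mathcal O).$$
This proves Claim 1.

For $0\le k\le r$, put $\mathfrak b_k(a)=(g_1(a)^\ell,\dots,g_k(a)^\ell)\subset A$.

**Claim 2.** *If $a,b\in I$ and $b-a\in I\,\mathfrak b_k(a)$, then $a\sim b$.*

We use induction on $k$, the case $k=0$ being trivial. We have $g_k(b)^\ell-g_k(a)^\ell\in I\,\mathfrak b_k(a)$. So Nakayama's lemma gives
$$\mathfrak b_k(a)=\mathfrak b_{k-1}(a)+\big(g_k(b)^\ell\big).$$
Write $b-a=\alpha+\beta$ with $\alpha\in I\,\mathfrak b_{k-1}(a)$ and $\beta\in g_k(b)^\ell I$, and put $c=a+\alpha=b-\beta$. Then $a\sim c$ by induction, and $b\sim c$ by Claim 1. This proves Claim 2.

Finally, $V(\mathfrak b_r(0))=V(I)$, so $I^N\subset I\,\mathfrak b_r(0)$ for some $N$. Apply Claim 2 with $a=0$ and $k=r$. ∎

### 4.3. The excision statement

**Proposition 4.6.** *Let $R$ be an essentially smooth semilocal $D$-algebra, not necessarily a domain, and let $\mathcal G$ be a reductive gerbe over $R$. Let $E$ be an object over $\operatorname{Spec}R\setminus V(I)$, where $V(I)$ has codimension at least $2$. If the generic fibre of $E$ extends to $R^h_I$, then it extends to $R$.*

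*Proof.* There are a neighbourhood $R'$ of $I$ and an object $F\in\mathcal G(R')$ that is generically isomorphic to $E$. Put $U'=\operatorname{Spec}R'\setminus V(IR')$. Then $T=\operatorname{Isom}(F|_{U'},E|_{U'})$ is a generically trivial torsor on $U'$ under the reductive $R'$-group $\operatorname{Aut}(F)$.

Apply Lemmas 4.4 and 4.5 to each connected component of $\operatorname{Spec}R'$. Multiply the resulting polynomials by powers of $s$ so that their degrees agree. We obtain $\mathcal U$, $\mathcal T$, a monic $h\in R'[s]$, and an integer $N$.

By Lemma 4.3, choose $\psi\in I^NR'$ such that $R'/v$ is finite over $R$, where $v=h(\psi)$. By Lemma 4.5, we have $\mathcal U_\psi=U'$ and $\mathcal T_\psi\simeq T$. By Lemma 4.4(2), the open set $\{v\ne0\}$ lies in $U'$, and $T$ is trivial over it. In other words,
$$V(IR')\subset V(v),\qquad E\simeq F\ \text{ over }R'[1/v].$$

Let $J\subset R$ be the ideal given by Lemma 4.1. Then $V(I)\subset V(J)$, so $E$ is defined on the complement of $V(J)$. Patch it with $F$ to obtain $\widetilde E\in\mathcal G(R)$.

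At a generic point outside $V(J)$, the object $\widetilde E$ agrees with $E$. A generic point inside $V(J)$ lifts to a generic point of $\operatorname{Spec}R'$ with the same residue field, and there $\widetilde E\simeq F\simeq E$. So $\widetilde E$ is the required extension. ∎

## 5. Proof of Theorem 2.1

If $R$ has positive characteristic $p$, we may take $D=\mathbb F_p$. Otherwise $D$ has characteristic zero. So we may assume that $D$ is excellent.

### 5.1. Essentially smooth rings

Let $R$ be an essentially smooth semilocal domain over $D$, and let $\xi\in\mathcal G(K)$ be unramified. Call an ideal $\mathfrak a\subset R$ *good* if $\xi$ extends to $R^h_{\mathfrak a}$. The unit ideal is good, since its henselization is the zero ring. We must show that the zero ideal is good.

**Claim.** *Suppose that $\xi$ comes from an object on the complement of a closed set $V(I)$ of codimension at least $2$. If $\mathfrak a+I$ is good, then so is $\mathfrak a$.*

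Let $S$ be the henselization of $R^h_{\mathfrak a}$ along $I$. Its quotient $S/IS=R^h_{\mathfrak a}/IR^h_{\mathfrak a}$ is henselian along $\mathfrak a$. So $S$ is henselian along $\mathfrak a+I$ [St, 0DYD]. It therefore receives a map from $R^h_{\mathfrak a+I}$, and $\xi$ extends to $S$.

Henselization commutes with filtered colimits. So $S$ is the colimit of the rings $(R')^h_{IR'}$, where $R'$ runs over the neighbourhoods of $\mathfrak a$. Hence $\xi$ extends to one of these rings. By Proposition 4.6 it extends to the corresponding $R'$. This proves the claim.

Suppose now that the zero ideal is not good. Let $\mathfrak a\neq R$ be maximal among the ideals that are not good. Then
$$\xi\text{ does not extend to }R_{\mathfrak q}\text{ for any prime }\mathfrak q\supset\mathfrak a.\tag{$*$}$$
Indeed, if it did, Lemma 2.2 would give an ideal $I$ as in the claim with $I\not\subset\mathfrak q$. The ideal $\mathfrak a+I$ would be good by maximality, and then $\mathfrak a$ would be good.

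For local $R$, we argue by induction on $\dim R$. By induction, $\xi$ extends to $R_{\mathfrak q}$ for every non-maximal prime $\mathfrak q$. So $(*)$ forces $V(\mathfrak a)$ to be the closed point, and $R^h_{\mathfrak a}=R^h$. Then $\mathfrak a$ is good by Corollary 3.3, a contradiction.

For semilocal $R$, statement $(*)$ contradicts the local case just proved.

### 5.2. Admissible rings

By Popescu's theorem [St, 07GC], $R$ is a filtered colimit of smooth $D$-algebras. In each of them, invert all elements that become units in $R$. This writes $R$ as a filtered colimit of essentially smooth semilocal domains $R_i$, such that an element of $R_i$ is a unit whenever its image in $R$ is. All these rings are regular and semilocal, hence factorial.

By Lemma 2.2, $\xi$ comes from an object $E$ on the complement of $V(a,b)$, for some coprime $a,b\in R$. For large $i$, the data $\mathcal G,a,b,E$ descend to data $\mathcal G_i,a_i,b_i,E_i$ over $R_i$. A common divisor of $a_i$ and $b_i$ becomes a unit in $R$, so it is a unit. Hence $V(a_i,b_i)$ has codimension at least $2$.

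By §5.1, some $F_i\in\mathcal G_i(R_i)$ is generically isomorphic to $E_i$. By (F1), $F_i$ and $E_i$ are Zariski locally isomorphic on the complement of $V(a_i,b_i)$. This complement contains the image of $\operatorname{Spec}K$. So the pullback of $F_i$ to $R$ extends $\xi$. ∎

## 6. Proofs of Theorems A, B and C

**Theorem A.** Apply Theorem 2.1 to $\mathcal G=BG$. The maps to $H^1(K,G)$ are injective by (F1) and twisting. ∎

**Theorem C(3).** The quotient stack $[Y/G]$ is a reductive gerbe. Its objects over a ring $S$ are $G$-torsors with an equivariant map to $Y$. The isomorphism classes of objects whose torsor is trivial are the $G(S)$-orbits in $Y(S)$.

The given orbit is therefore an unramified object over $K$. By Theorem 2.1 it extends to $R$. The underlying $G$-torsor of the extension is generically trivial, hence trivial by (F1). So the extension comes from a point of $Y(R)$ in the given orbit. ∎

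**Theorem B.** We use the basic theory of parabolic subgroups in [SGA3, XXVI §§1–3]. Let $P\subset G_K$ be parabolic, with Levi subgroup $L$. The scheme of types of parabolic subgroups is finite étale over $R$, so the type of $P$ extends to $R$.

Let $Y$ be the scheme of pairs consisting of a parabolic subgroup of this type and a Levi subgroup of it. Étale locally, $Y$ is the quotient of $G$ by a Levi subgroup, so Theorem C(3) applies to it.

Let $\mathfrak p$ have height one. The scheme of parabolic subgroups is projective, so $P$ extends to a parabolic subgroup over $R_{\mathfrak p}$. This extension has a Levi subgroup, because the base is affine. The generic fibre of that Levi subgroup is $P(K)$-conjugate to $L$. Hence the $G(K)$-orbit of $(P,L)$ meets $Y(R_{\mathfrak p})$. By Theorem C(3), it meets $Y(R)$. ∎

**Theorem C(1).** Write the extension as $1\to G^0\to G\to\Gamma\to1$, and let $\xi$ be a $G$-torsor over $K$ that extends to every $R_{\mathfrak p}$.

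Over a connected normal Noetherian scheme, the connected components of a $\Gamma$-torsor are finite étale; for constant $\Gamma$ see [SGA3, X 5.14]. So generic isomorphisms of $\Gamma$-torsors extend uniquely. Also, by Zariski–Nagata purity, $\xi/G^0$ extends to a $\Gamma$-torsor $\bar E$ over $R$.

The stack of $G$-torsors $E$ equipped with an isomorphism $E/G^0\simeq\bar E$ is a reductive gerbe, and $\xi$ is an unramified object of it. Apply Theorem 2.1. ∎

**Theorem C(2).** The forms of a split reductive group $G_0$ correspond to the torsors under $\operatorname{Aut}(G_0)$. This group is an extension of a constant group by $G_0^{\mathrm{ad}}$ [SGA3, XXIV 1.3]. Apply Theorem C(1). ∎
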